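# Fully Dynamic Planar Width in Subpolynomial Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The width of a planar point set is the width of the narrowest strip containing it. We maintain the exact width under insertions and deletions deterministically, in $2^{O(\sqrt{\log n})}$ worst-case time per update. The best previous bound was $O(\sqrt n\log^3 n)$ amortized (Chan, 2001). For a fixed threshold, we maintain whether the width is at most that threshold in polylogarithmic worst-case time. The subpolynomial bound also holds for the minimum-perimeter enclosing rectangle, the largest disk inside the convex hull, and the penetration depth of two convex hulls.

## 1. Introduction

### Previous results

The width can be computed in linear time from the convex hull. Maintaining it is hard for two reasons. One update can change a linear number of hull edges, and the answer depends on how edges are paired with vertices on the opposite side.

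| Setting | Time per update | Source |
|---|---|---|
| Fixed threshold, all updates known in advance | $O(\log^3 n)$ amortized | Agarwal and Sharir [1] |
| Exact, random update sequence | $O(\log n)$ expected | Eppstein [13] |
| Exact, only insertions or only deletions | $O(n^\varepsilon)$ amortized | Eppstein [14] |
| Exact, only deletions | $O(\log^3 n)$ amortized | Chan [7] |
| **Exact, arbitrary online updates** | $O(\sqrt n\log^3 n)$ amortized | Chan [7] |

Approximations can be maintained in polylogarithmic time [15, 22]. Eppstein [14] asked for an efficient fully dynamic exact algorithm. Chan's bound [7] has, to my knowledge, not been improved since 2001; it is still the bound quoted by Ahn and Bae [2]. In his paper on dynamic data structures via shallow cuttings [9], Chan cites width as a problem for which even sublinear update time is challenging, but does not treat it.

### New results

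We use the real RAM with square roots. Point sets start empty, and $n\ge2$ is an upper bound on their total size. Standard global rebuilding [20] lets $n$ be the current size instead. We do not assume general position.

**Theorem 1.** The exact width of a planar point set, and a strip attaining it, can be maintained deterministically under online insertions and deletions in $2^{O(\sqrt{\log n})}$ worst-case time per update, using $n\,2^{O(\sqrt{\log n})}$ space.

**Theorem 2.** For a threshold $\omega$ fixed in advance, whether the width is at most $\omega$ can be maintained deterministically under online insertions and deletions in $\log^{O(1)}n$ worst-case time per update.

Theorem 1 comes from a more general structure.

**Theorem 3.** Let $c$ be a constant, let $P_1,\dots,P_c$ be dynamic planar point sets, and let
$$K=\operatorname{conv}P_1+\dots+\operatorname{conv}P_c$$
be the Minkowski sum of their hulls. A deterministic structure of size $n\,2^{O(\sqrt{\log n})}$ supports each of the following in $2^{O(\sqrt{\log n})}$ worst-case time:

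- inserting or deleting a point of any $P_i$;
- deciding whether a query point lies in $K$ and, if so, finding its distance to the boundary of $K$;
- finding a largest disk contained in $K$.

Thus fully dynamic width has update time $n^{o(1)}$. I do not obtain a polylogarithmic bound for the exact value, and I have not optimized the constants in the exponents.

### Method and credit

The starting point is the central idea of [9], which goes back to [8] and was refined in [16]. A shallow cutting anticipates what a bounded number of deletions can expose. The few objects that meet many of its cells are set aside, so that deleting any other object has only local consequences.

Section 3 uses this idea to cover the hull by polylogarithmically many convex chains that change slowly, even when the hull does not. It then shows that such a cover suffices to maintain a *Minkowski sum* of hulls with polylogarithmically many list operations per update. The tree used there is related to the interval tree of [6]. The worst-case schedule is background rebuilding in the style of [19, 20].

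Section 4 builds lists of polygon edges that support splitting, concatenation, translation and nearest-edge queries. Each node of a high-degree tree stores the solutions of a few linear programs, and these confine any query to three children. The objectives of the programs form a weak net for points on a circle, as in [3, 11]. We solve the programs by a deterministic form of Clarkson's iteration [12]; see also [5]. Related ways of narrowing a proximity query to a few candidate sites appear in [4, 18].

## 2. Support functions and ropes

Let $h_K(u)=\max_{p\in K}\langle p,u\rangle$. Support functions add under Minkowski sums. We assume the $P_i$ are nonempty at query time, since otherwise $K$ is empty.

Cover the unit circle by four quarter arcs, and keep one rotated copy of the data structure for each. We describe the copy for
$$u(x)=\frac{(x,1)}{\rho(x)},\qquad \rho(x)=\sqrt{1+x^2},\qquad -1\le x\le1 .$$

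Map each $p\in P_i$ to the line $\ell_p(x)=p_1x+p_2$, and give this line *colour* $i$. Let $f_i$ be the upper envelope of the lines of colour $i$, and let $G=f_1+\dots+f_c$. Then
$$h_K(u(x))=G(x)/\rho(x).$$

A *rope* is a list of *knots* $(x_1,y_1),\dots,(x_m,y_m)$ with $x_1<\dots<x_m$. It represents their piecewise linear interpolant. A knot need not be a true breakpoint. The *rope operations* are:

- create a rope with one knot;
- read the length, the $k$-th knot, or the knots adjacent to a given abscissa;
- split a rope at a given abscissa;
- concatenate two ropes, the first lying entirely to the left of the second;
- *shear* a rope, that is, add a given linear function of $x$ to all ordinates.

These operations are nondestructive: their arguments remain available. Restricting a represented function to a subinterval takes $O(1)$ rope operations.

Suppose we have ropes representing $G$ on $[-1,1]$ for all four arcs. Let $\mathcal U$ be the set of unit vectors corresponding to their knots, and put
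$$\mu(q)=\min_{u\in\mathcal U}\big(h_K(u)-\langle q,u\rangle\big).$$

**Lemma 4.** We have $q\in K$ if and only if $\mu(q)\ge0$. In that case $\mu(q)$ equals the minimum of $h_K(u)-\langle q,u\rangle$ over all unit vectors, which is the distance from $q$ to the boundary of $K$.

*Proof.* Let $g(u)=h_K(u)-\langle q,u\rangle$, so that $q\in K$ exactly when $g\ge0$. In particular, $\mu(q)<0$ implies $q\notin K$.

Any unit vector can be written as $u=\alpha u'+\alpha' u''$, with $u',u''$ consecutive in $\mathcal U$ and $\alpha,\alpha'\ge0$. The triangle inequality gives $\alpha+\alpha'\ge1$. The function $g$ is linear on the cone spanned by $u'$ and $u''$. So if $\mu(q)\ge0$, then $g(u)\ge(\alpha+\alpha')\mu(q)\ge\mu(q)$. ∎

## 3. Maintaining a Minkowski sum with few rope operations

**Proposition 5.** Ropes for $G$ and for each $f_i$ can be maintained deterministically with $\log^{O(1)}n$ rope operations and $\log^{O(1)}n$ additional time per update, in the worst case. Every rope has at most $n\log^{O(1)}n$ knots. If a rope operation takes time at most $\Lambda$, the total space is $n\Lambda\log^{O(1)}n$.

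Call $x$ *generic* if the distinct lines under consideration have distinct values at $x$. All but finitely many $x$ are generic.

A *chain* is a set of lines with distinct *anchors* in $(-1,1)$, such that each line is highest in the set at its own anchor. Every subset of a chain is a chain. We also need the following property.

> **(∗)** In a chain, the line with the smallest anchor is highest everywhere to the left of that anchor. The symmetric statement holds for the largest anchor.

Indeed, suppose $\ell,\ell'$ have anchors $x<x'$. Then $\ell-\ell'$ is nonnegative at $x$ and nonpositive at $x'$, so it is nonnegative to the left of $x$.

### 3.1 Blocks

We use planar shallow cuttings in the following form.

**Lemma 6** (Matoušek [17]; deterministic construction by Chan and Tsakalidis [10]). There is an integer constant $a$ with the following property. Given $m$ lines and an integer $k\ge1$, one can compute in $O(m\log(2m))$ time a family $\Gamma$ of subsets such that:

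- each subset has size at most $ak$, and their total size is at most $am$;
- for every generic $x$, some subset contains the $\min(k,m)$ highest lines at $x$.

For $k<m$, the subsets are the conflict lists of the $O(m/k)$ upward-unbounded cells of a $k$-shallow cutting. For $k\ge m$, take the whole set. Degeneracies can be removed by symbolic perturbation, which preserves the order of the lines at each generic $x$.

The next lemma is the pruning idea of [8, 9] in the form we need. Evicting a few lines at each deletion follows the conference version of [8].

**Lemma 7.** For a set $H$ of $m\le n$ lines, one can build in $m\log^{O(1)}n$ time a *block*. It consists of $O(\log n)$ disjoint chains contained in $H$ and supports an operation $\mathrm{Report}(\ell)$ for $\ell\in H$. Each call takes $\log^{O(1)}n$ time and outputs $O(\log^3 n)$ lines of $H$, which we call *evicted*.

At all times, the following holds for every generic $x\in(-1,1)$ and every $\ell\in H$. If all lines of $H$ above $\ell$ at $x$ have been reported, then $\ell$ belongs to one of the chains or has been evicted.

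*Proof.* We build the block in rounds. In the first round, put $\tau=\lceil\log_2m\rceil$, $k_i=2^{\tau-i}$ and $H_0=H$. For $i=0,\dots,\tau-1$:

1. Apply Lemma 6 to $H_i$ and $k_i$, obtaining $\Gamma_i$.
2. Let $H_{i+1}$ consist of the lines of $H_i$ that lie in at most $2a\tau$ sets of $\Gamma_i$.
3. For each $C\in\Gamma_i$, store the list $C\cap H_{i+1}$, with a cursor at its start.

Each execution of step 2 discards at most $m/(2\tau)$ lines, so $|H_\tau|\ge m/2$. The chain of this round consists of the lines contributing an edge to the upper envelope of $H_\tau$ over $(-1,1)$. Each is anchored at an interior point of its edge.

The next round does the same with $H\setminus H_\tau$, and so on. There are $O(\log n)$ rounds. In each round, a line lies in at most $2a\tau^2$ stored lists. It therefore lies in $O(\log^3n)$ lists overall, and we store pointers to these.

$\mathrm{Report}(\ell)$ advances the cursor of every list containing $\ell$ by $2a$ positions, stopping at the end of the list. It evicts the lines passed over. The lists themselves never change.

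To prove the guarantee, consider the round in which $\ell\in H_\tau$. Let $r_i$ be the rank of $\ell$ from the top in $H_i$ at $x$. Then $r_0\le k_0$. If $r_\tau\le k_\tau=1$, then $\ell$ is in the chain of that round.

Otherwise, there is an $i$ with $r_i\le k_i$ and $r_{i+1}>k_{i+1}$. Some $C\in\Gamma_i$ contains $\ell$ and all lines of $H_i$ above it at $x$. The list $C\cap H_{i+1}$ thus contains $\ell$ and at least $k_{i+1}=k_i/2$ reported lines. These reports suffice to advance its cursor by $ak_i\ge|C|$ positions. Hence $\ell$ has been evicted. ∎

### 3.2 Summing the envelopes of a few chains

A *record* consists of a line, its anchor, and the name of its chain. All lines in a chain have the same colour.

The envelopes of different chains may cross many times, and the breakpoints of different colours may interleave arbitrarily. The next lemma shows that neither causes difficulty.

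**Lemma 8.** Suppose a changing set of at most $N$ records always forms at most $L$ chains. We can maintain a rope for the upper envelope of each colour present, and for every sum of these envelopes. Inserting or deleting a record is nondestructive and takes $(L\log(2N))^{O(1)}$ rope operations and additional time. All ropes have $O(NL)$ knots.

*Proof.* Store the records at the leaves of an AVL tree, sorted by anchor, with ties broken by chain name. Let $Z$ be the sequence of records below a node. Write $f_{Z,i}$ for the upper envelope of its lines of colour $i$, with $f_{Z,i}=-\infty$ if there are none. The node stores:

- the first and last record in $Z$ of each chain that occurs in $Z$;
- for every set $T$ of colours occurring in $Z$, a rope for $G_{Z,T}=\sum_{i\in T}f_{Z,i}$ on $[-1,1]$. Here $G_{Z,\emptyset}=0$.

There are at most $2^c=O(1)$ ropes per node, and at a leaf each has two knots. With path copying, an update creates $O(\log (2N))$ nodes. It therefore suffices to compute a node's data from the data of its children.

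Let $Z'$ and $Z''$ be the children's sequences, and let $\xi$ be the last anchor in $Z'$. The first and last records are easy to combine. We construct $G_{Z,T}$ on $[-1,\xi]$; the interval $[\xi,1]$ is symmetric.

Let $Y_i$ contain the line of the first record in $Z''$ of each chain of colour $i$. The sets $Y_i$ have at most $L$ lines in total. All anchors in $Z''$ are at least $\xi$, so (∗) gives
$$f_{Z,i}(x)=\max\Big(f_{Z',i}(x),\ \max_{\ell\in Y_i}\ell(x)\Big)\qquad\text{for }x\le\xi. \tag{1}$$

Suppose colour $i$ occurs in $Z'$, and let $\ell\in Y_i$. The function $\ell-f_{Z',i}$ is concave, so the set where it is nonnegative is an interval, possibly empty. We find this interval by binary search in the rope for $G_{Z',\{i\}}$: first locate the maximum of the difference, then the zero on each side.

Cut $[-1,\xi]$ at the endpoints of all these intervals and at the breakpoints of the upper envelopes of the $Y_i$. This gives $O(L)$ pieces. By (1), on each piece every $f_{Z,i}$ with $i\in T$ coincides either with $f_{Z',i}$ or with a single line of $Y_i$. Evaluating at the midpoint tells us which. On that piece we therefore have
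$$G_{Z,T}=G_{Z',T'}+(\text{a known linear function})$$
for a known $T'\subseteq T$.

For each piece, restrict the rope for $G_{Z',T'}$ to it and apply the shear. Then concatenate the results, dropping repeated end knots. This gives the required rope within the stated cost.

Finally, every knot abscissa at a node is $\pm1$ or a cut point of that node or one of its descendants. Each node has $O(L)$ cut points, including $\xi$. So a rope has $O(NL)$ knots. ∎

### 3.3 Batches of updates

A *version* represents a set of *live* lines of each colour. It consists of:

- a dictionary of the live lines;
- a sequence of blocks for each colour;
- a dictionary of the cursor positions in those blocks;
- a tree of records, as in Lemma 8.

The dictionaries are balanced trees updated by path copying. Apart from their cursors, blocks are immutable. We can therefore derive a new version without altering the old one.

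A *batch* changes the live set to a new set of size at most $n$. Let $D$ and $I$ be the disjoint sets of deleted and inserted lines. For each colour, do the following.

1. For each $\ell\in D$, remove $\ell$ from the live set. For every block containing $\ell$, call $\mathrm{Report}(\ell)$, and delete that block's record for $\ell$ if one is present.
2. Add $I$ to the live set. Let $X$ be the set of lines evicted in step 1 that are now live.
3. Build a new block on $I\cup X$, and insert a record for each line of its chains.

The *depth* of a version is the number of batches leading to it from the empty version.

**Lemma 9.** In every version and for every colour, the records and the live lines have the same upper envelope on $[-1,1]$. At depth $O(\log n)$, a batch of $k$ changes takes $(k+1)\log^{O(1)}n$ rope operations and additional time.

*Proof.* Fix a colour. The line of every record is live. For the converse, let $x\in(-1,1)$ be generic for the lines of all blocks, and let $\ell$ be the highest live line at $x$. Let $b$ be the newest block containing $\ell$. Such a block exists because every inserted line enters one.

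The line $\ell$ has not been deleted since $b$ was built, since its reinsertion would have put it in a newer block. It has not been evicted from $b$ either, since step 3 would then have put it in a newer block.

Every line of $b$ above $\ell$ at $x$ was live when $b$ was built and is not live now. All such lines have therefore been reported to $b$. By Lemma 7, $\ell$ lies in a chain of $b$, and its record is still present. So the two envelopes agree at generic $x$, and by continuity on all of $[-1,1]$.

At depth $O(\log n)$ there are $O(\log n)$ blocks, each with at most $n$ lines. Lemma 8 thus applies with $L=O(\log^2n)$ and $N=O(n\log n)$. Step 1 makes $O(k\log n)$ reports, so $|I\cup X|=O(k\log^4n)$. Evictions cause no further reports. The cost now follows from Lemmas 7 and 8. ∎

### 3.4 A worst-case schedule

*Proof of Proposition 5.* Count a rope operation as one step. By Lemma 9, a batch of $k$ changes at depth $O(\log n)$ takes at most $(k+1)\Phi$ steps, where $\Phi=\log^{O(1)}n$.

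Let $J=\lceil\log_2n\rceil$. For $0\le j\le J$ and every multiple $t$ of $2^j$, we define a version $V_j(t)$ representing the lines after update $t$. For $t\le0$ it is the empty version. For $t>0$:

- $V_J(t)$ is obtained from the empty version by one batch inserting all lines live at time $t$.
- For $j<J$, $V_j(t)$ is obtained by one batch from $V_{j+1}(t')$, where
$$t'=2^{j+1}\big(\lfloor t/2^{j+1}\rfloor-1\big).$$

Note that $2^{j+1}\le t-t'\le3\cdot2^j$. Every version has depth at most $J+1$, and a batch at level $j$ has $O(2^j)$ changes. We compute each batch from a log of the last $2^{J+2}$ updates. At level $J$ we also use the live set of $V_J(t-2^J)$.

Spread the construction of $V_j(t)$ evenly over updates $t,\dots,t+2^j-1$. The version it needs is ready beforehand, because $V_{j+1}(t')$ is finished by update $t'+2^{j+1}-1<t$. Likewise, $V_J(t-2^J)$ is finished by update $t-1$.

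Each level runs one construction at a time and performs $O(\Phi)$ steps per update. The total is $O(\Phi\log n)$ steps per update. The version $V_0(t)$ is completed during update $t$, and the root of its record tree holds the required ropes.

For space, let each construction allocate from its own memory region, of size $O(2^j\Phi\Lambda)$ at level $j$. A level-$i$ version descended from $V_j(t)$ has time index at most $t+3(2^j-2^i)$. Hence no construction or query reads the region of $V_j(t)$ after time $t+3\cdot2^j$. Four regions per level, reused cyclically, suffice. Their total size is $O(n\Phi\Lambda)$. ∎

## 4. Ropes with nearest-edge queries

For a knot $e=(x,y)$, put $u_e=u(x)$ and $h_e=y/\rho(x)$. The points $u_e$ of a rope are distinct and appear in order along the unit circle.

**Proposition 10.** On ropes with at most $M$ knots, all rope operations can be implemented deterministically in $2^{O(\sqrt{\log M})}$ worst-case time. Within the same bound, given $q\in\mathbb R^2$, we can find a knot minimizing $h_e-\langle q,u_e\rangle$.

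### 4.1 Linear programs on knots

A *plane* is an affine function $A:\mathbb R^2\to\mathbb R$. A knot $e$ *violates* $A$ if $h_e<A(u_e)$.

For $w\in\mathbb R^2$, let $\prec_w$ order the planes lexicographically by $(A(w),\partial_1A,\partial_2A)$. Say that a finite set $S$ of knots *surrounds* $w$ if $w$ is interior to $\operatorname{conv}\{u_e:e\in S\}$. In that case, let $\operatorname{opt}_w(S)$ be the $\prec_w$-greatest plane violated by no knot of $S$. It exists because the feasible planes with $A(w)$ at least a given constant form a compact set.

A *basis* of $S$ for $w$ is a subset $\beta\subseteq S$ of at most three knots such that every plane $A\succ_w\operatorname{opt}_w(S)$ is violated by a knot of $\beta$.

A basis always exists. To see this, view planes as points of $\mathbb R^3$. The planes greater than the optimum form a convex set, and this set has no point in common with the intersection of the constraint halfspaces. By Helly's theorem, at most four of these convex sets already have empty intersection. The halfspaces alone have a common point, so at most three of the four are halfspaces.

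For an explicitly listed $S$, the optimum and a basis can be found in $|S|^{O(1)}$ time by trying all triples.

Shearing by the line $\ell_p$ adds $\langle p,u_e\rangle$ to every $h_e$. If we also add $\langle p,\cdot\rangle$ to every plane, both violation and the order $\prec_w$ are preserved. A stored optimum and its basis can therefore be carried through a shear in constant time.

### 4.2 The tree and its certificates

Let $B=2^{\lceil\sqrt{\log_2M}\rceil}$. Store the knots at the leaves of a $(B,2B)$-tree. All leaves have the same depth, and internal nodes have between $B$ and $2B$ children, except that the root may have as few as two. The height is at most $\eta=O(\sqrt{\log M})$.

Nodes are immutable and may be shared between ropes. Every pointer, including the pointer to the root, carries a shear that applies to everything below it. Searches accumulate these shears and apply them to the data they read. We leave this implicit from now on.

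Let $S_v$ be the list of knots below a node $v$. The node stores the length of $S_v$ and its first and last knots. An internal node also stores a *certificate*, defined as follows.

Let the children be $v_1,\dots,v_m$, and let $g_i=u_e$ for the first knot $e$ of $v_i$. For every $i_1<i_2<i_3<i_4$, take the crossing point of the chords $g_{i_1}g_{i_3}$ and $g_{i_2}g_{i_4}$. Let $W_v$ be the set of these $O(B^4)$ points. Each is surrounded by the four knots that define it.

For each $w\in W_v$, the certificate contains the plane $A_w=\operatorname{opt}_w(S_v)$ and a basis $\beta_w$. The *sample* $R_v$ consists of the first knot of $S_v$ and all knots of these bases. It has size $O(B^4)$.

Let $\gamma_i$ be the closed circular arc from the first to the last knot of $v_i$.

**Lemma 11.** A convex set that meets four of the arcs $\gamma_i$ contains a point of $W_v$.

*Proof.* Renumber the four arcs as $1,2,3,4$ in order, and choose a point $p_j$ of the convex set on arc $j$. Along the circle,
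$$g_1\le p_1<g_2\le p_2<g_3\le p_3<g_4\le p_4 .$$
Let $w$ be the crossing point of $g_1g_3$ and $g_2g_4$. We show that $w$ lies in the quadrilateral $p_1p_2p_3p_4$.

Take indices modulo 4. Consider the closed halfplane bounded by the line $p_{j-1}p_j$ that contains the quadrilateral. The only points of the circle outside it are those on the open arc from $p_{j-1}$ to $p_j$. Neither $g_{j-1}$ nor $g_{j+1}$ lies on that arc. So the halfplane contains the chord $g_{j-1}g_{j+1}$, and hence contains $w$. This holds for all four sides. ∎

**Lemma 12 (three children suffice).** Let $A$ be a plane violated by no knot of $R_v$. In $B^{O(1)}$ time we can find at most three children of $v$ that together contain every knot of $S_v$ violating $A$.

*Proof.* Consider the convex set
$$\Omega=\{u\in\mathbb R^2: A(u)>A_w(u)\text{ for all }w\in W_v\}.$$
If $e\in S_v$ violates $A$, then $A(u_e)>h_e\ge A_w(u_e)$ for every $w\in W_v$. So $u_e\in\Omega$.

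On the other hand, fix $w\in W_v$. No knot of $\beta_w$ violates $A$, so $A\preceq_wA_w$. In particular $A(w)\le A_w(w)$, and thus $w\notin\Omega$.

By Lemma 11, $\Omega$ meets at most three arcs $\gamma_i$, and we return the corresponding children. To find them, cut each arc by the $O(B^4)$ lines defining $\Omega$. Test the endpoints and one interior point of each resulting piece for membership in $\Omega$. ∎

### 4.3 Queries

To minimize $h_e-\langle q,u_e\rangle$ over $S_v$ for an internal node $v$, first compute the minimum $z$ over $R_v$. No knot of $R_v$ violates the plane $A(u)=z+\langle q,u\rangle$. The knots with value smaller than $z$ are exactly those violating $A$.

Apply Lemma 12, recurse into the at most three children it returns, and output the best knot seen. The time is
$$3^\eta B^{O(1)}=2^{O(\sqrt{\log M})}.$$

### 4.4 Computing certificates

It remains to build the certificate of a new node without reading all its knots.

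**Lemma 13.** Let $E$ be an explicit set of knots surrounding $w$. Let $\mathcal N$ be a set of nodes of height at most $\eta$ whose subtrees already have their certificates. Put $S=E\cup\bigcup_{v\in\mathcal N}S_v$. Then $\operatorname{opt}_w(S)$ and a basis can be computed in time
$$\big(2^\eta B\,(|E|+|\mathcal N|)\big)^{O(1)}.$$

*Proof.* Use the following procedure, $\mathrm{Solve}(E,\mathcal N)$.

1. Move the knots of any leaves in $\mathcal N$ into $E$, and remove those leaves from $\mathcal N$. If $\mathcal N$ is now empty, solve the explicit problem and return.
2. Set $E'=E\cup\bigcup_{v\in\mathcal N}R_v$ and $\mathcal N_0=\emptyset$.
3. For $r=0,1,2$, compute the plane $A_r=\mathrm{Solve}(E',\mathcal N_r)$. Apply Lemma 12 to $A_r$ at every $v\in\mathcal N$, and add the returned children to $\mathcal N_r$ to form $\mathcal N_{r+1}$.
4. Return $A_3=\mathrm{Solve}(E',\mathcal N_3)$, together with its basis.

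Lemma 12 applies in step 3 because $R_v\subseteq E'$.

We prove correctness by induction on the maximum height in $\mathcal N$. Put $S_r=E'\cup\bigcup_{v\in\mathcal N_r}S_v$, so that $A_r=\operatorname{opt}_w(S_r)$. Let $A^*=\operatorname{opt}_w(S)$, with basis $\beta$. Since $S_0\subseteq\dots\subseteq S_3\subseteq S$,
$$A_0\succeq_wA_1\succeq_wA_2\succeq_wA_3\succeq_wA^* .$$

Suppose $A_3\ne A^*$. Then each $A_r$ is violated by some $e_r\in\beta$, and necessarily $e_r\notin S_r$. For $r\le2$, Lemma 12 gives $e_r\in S_{r+1}$. So $e_0,e_1,e_2,e_3$ are distinct, contradicting $|\beta|\le3$. Hence $A_3=A^*$, and a basis of $S_3$ is also a basis of $S$.

The recursion has depth at most $\eta$ and branching factor four. The number of nodes in a call grows by a factor of at most nine per level. Every call therefore has at most $9^\eta|\mathcal N|$ nodes and $|E|+O(9^\eta B^4|\mathcal N|)$ explicit knots. Its own work is polynomial in these numbers and in $B$. ∎

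*Proof of Proposition 10.* Section 4.3 handles queries. A shear changes only the pointer to the root, and reading a knot is an ordinary tree search.

For splitting and concatenation, use the standard $(B,2B)$-tree algorithms with path copying. When a node is copied, push its incoming shear onto the outgoing pointers of the copy. The resulting trees contain $O(\eta)$ new nodes. All other nodes keep their certificates.

Compute the certificates of the new nodes bottom-up. For a new node $v$ and each $w\in W_v$, apply Lemma 13, taking $E$ to be the four knots defining $w$ and $\mathcal N$ to be the children of $v$. The total time is
$$O(\eta B^4)\cdot(2^\eta B)^{O(1)}=2^{O(\sqrt{\log M})}.\qquad∎$$

## 5. Proofs of the theorems

**Proof of Theorem 3.** For each of the four arcs, run Proposition 5 with the ropes of Proposition 10. Since $M=n\log^{O(1)}n$, the update time and space are as claimed.

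Four minimization queries give $\mu(q)$ and a direction attaining it. By Lemma 4, this answers the point query.

Also by Lemma 4, a disk with centre $q$ and radius $r\ge0$ lies in $K$ exactly when no knot of the four ropes violates $A(u)=r+\langle q,u\rangle$. Here all directions are expressed in the original coordinates. A largest disk is therefore found by maximizing $A(0)$.

Apply Lemma 13 with $w=0$, with $\mathcal N$ the four roots, and with $E$ the end knots of the four ropes, which surround the origin. Each use of Lemma 12 is carried out in the rotated coordinates of the rope concerned. ∎

**Proof of Theorem 1.** Take $P_1=P$ and $P_2=-P$. Then $h_K(u)=h_P(u)+h_P(-u)\ge0$ is the width of $P$ in direction $u$. By Lemma 4, the width of $P$ is $\mu(0)$, which we compute after every update. Evaluating the ropes for $f_1$ and $f_2$ in the minimizing direction gives the two sides of the strip. ∎

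**Proof of Theorem 2.** Use the same reduction with a simpler implementation of ropes. Associate with each knot $(x,y)$ the point
$$(x,\ y-\omega\rho(x)).$$
By Lemma 4, the width is at most $\omega$ exactly when one of these points, in one of the four ropes for $G$, has ordinate at most zero. A shear adds a linear function to these ordinates, so it preserves which points are vertices of their lower convex hull.

Store a rope in a leaf-oriented AVL tree, with path copying and with shears on the pointers. As in [21], the lower hull at a node is a prefix of its left child's hull followed by a suffix of its right child's hull. Store the lengths of this prefix and suffix. The $k$-th hull vertex at a node can then be read in $O(\log M)$ time.

At a new node, find the common lower tangent of the children's hulls by nested binary search, using $O(\log^2M)$ such reads. A rope operation creates $O(\log M)$ nodes, so it takes $O(\log^4M)$ time. The lowest point is found by binary search on the root's hull. Proposition 5 now gives the theorem. ∎

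**Corollary 14.** Each of the following can be maintained deterministically in $2^{O(\sqrt{\log n})}$ worst-case time per insertion or deletion:

1. a minimum-perimeter rectangle, of arbitrary orientation, enclosing $P$;
2. a largest disk inside $\operatorname{conv}P$;
3. the penetration depth of $\operatorname{conv}P$ and $\operatorname{conv}Q$, that is, the infimum length of a translation that makes them disjoint.

*Proof.* For (1), let $P_1,\dots,P_4$ be the rotations of $P$ by multiples of $90^\circ$. The smallest enclosing rectangle with side normal $u$ has perimeter $2h_K(u)\ge0$. The optimum is therefore $2\mu(0)$, and the ropes for the $f_i$ give the sides.

For (2), take $c=1$ in Theorem 3.

For (3), take $P_1=P$ and $P_2=-Q$. The depth is $\mu(0)$ if $0\in K$, and zero otherwise. ∎

The only superpolylogarithmic cost in these results comes from Proposition 10. A polylogarithmic implementation of that proposition would give polylogarithmic worst-case update time for the exact width.
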